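\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\cEnd}{\mathcal{E}nd\,}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bd}{\mathbf d}

\begin{document}

\title{Characteristic cycles of automorphic sheaves\\
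in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the characteristic cycle of the automorphic sheaf attached
to an irreducible $\ell$-adic local system of rank $n$ on a projective
smooth curve of genus $g\geqq 2$ in characteristic $p>0$.
For every $n$ and every $p$, it is the cycle of the scheme theoretic
zero fiber of the Hitchin morphism.
In particular, the singular support is the whole global nilpotent cone
and the generic rank is $\prod_{i=1}^n i^{(2i-1)(g-1)}$.
The proof replaces the automorphic sheaf by a sum of Eisenstein series
and deforms the nilpotent cone to the Hitchin fiber of a totally
reducible spectral curve.
\end{abstract}

Let $X$ be a connected projective smooth curve of genus $g\geqq 2$ over
an algebraically closed field $k$ of characteristic $p>0$ and let
$\ell\neq p$ be a prime number.
To an irreducible $\Ql$-local system $E$ of rank $n$ on $X$, the
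geometric Langlands correspondence \cite{Dr}, \cite{La1}, \cite{FGV},
\cite{Ga2} attaches a Hecke eigensheaf $\Aut_E$. It is a perverse sheaf
on the stack $\Bun_n$ of vector bundles of rank $n$ on $X$.
Its characteristic cycle, in the sense of Beilinson \cite{Be} and Saito
\cite{CC}, is a cycle on the stack $T^*\Bun_n$ of Higgs bundles.
This stack contains the global nilpotent cone $\cN$, the scheme
theoretic fiber at $0$ of the Hitchin morphism.

Our main result, Theorem \ref{thmCC}, is the equality
\begin{equation*}
CC\,\Aut_E=[\cN]
\tag{\ref{eqmain}}
\end{equation*}
for all $n$ and $p$. On the right hand side, each irreducible component
is counted with the length of $\cN$ at its generic point.
The equality is understood on smooth charts of $\Bun_n$, as explained in
Subsection \ref{ssmain}.
We deduce in Corollary \ref{corrk} that $\Aut_E$ is lisse exactly on the
open substack of very stable bundles and that its rank there is
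\begin{equation*}
2^{3(g-1)}\,3^{5(g-1)}\cdots n^{(2n-1)(g-1)}.
\tag{\ref{eqrk}}
\end{equation*}

Laumon introduced the global nilpotent cone and conjectured that it
contains the singular support of $\Aut_E$ \cite{La1}, \cite{La2}.
For $n=2$, the multiplicity $2^{3g-3}$ of the zero section was found by
Deligne \cite[Remarque 5.5.2]{La1}.
Over the complex numbers, Beilinson and Drinfeld \cite{BD} constructed
eigensheaves with characteristic cycle $[\cN]$ from opers, and
(\ref{eqmain}) is proved for every irreducible $E$ by Gaitsgory and
Raskin \cite[Section 6.2]{GR1}, who also treat other reductive groups.
For the central quotients of $SL_n$ over the complex numbers, see
\cite{SL}.

In positive characteristic, the inclusion conjectured by Laumon is proved
in \cite[Theorem 14.4.3]{AGKRRV} under some restrictions on $p$, and the
categorical correspondence for $GL_n$ is obtained in \cite{GR2} by
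specialization from characteristic $0$.
To our knowledge, the multiplicities had not been determined.
The proof over the complex numbers moves $E$ to an oper in a connected
moduli space, whereas an irreducible $\ell$-adic local system is the only
point of its connected component in the moduli space of \cite{AGKRRV}.
Nor can one simply specialize the result, since characteristic cycles do
not commute with nearby cycles in general \cite[Example 2.3.2]{Sa}.

The proof of (\ref{eqmain}) consists of two independent parts.
In Section \ref{sEis}, we remove the local system from the problem.
By a theorem of Saito and Yatagawa \cite{SY}, the characteristic cycle of
a complex depends only on the Euler characteristics of its pull-backs.
We show in Corollary \ref{corAE} that these Euler characteristics are, up
to sign, the same for $\Aut_E$ as for the sum $\Eis_n$ over all degrees
of Laumon's Eisenstein series \cite{La3} with constant coefficients.
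First, a theorem of Deligne allows us to replace $E$ by the constant
local system in the Whittaker integral defining $\Aut_E$.
Then, in Proposition \ref{prEis}, we compute the difference between this
integral and the Eisenstein series. It is divisible by
$(1-u)^{2g-2}$, the generating series of the Euler characteristics of the
symmetric powers of $X$, and hence it vanishes at $u=1$.
The use of Deligne's theorem to change the local system is taken from
\cite[Section 6]{FGV}. The idea of comparing Laumon's construction for a
split local system with Eisenstein series goes back to \cite{La3} and
\cite{Ga1}.

In Section \ref{sCC}, we compute the characteristic cycle of $\Eis_n$.
Each of its terms is the direct image of the constant sheaf on a smooth
stack of flags, projective over $\Bun_n$.
As in \cite{Gi}, the direct image of the zero section lies in $\cN$, so
it has the smallest possible dimension.
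Under this condition, characteristic cycles commute with direct image.
This is proved by Saito \cite{Sa} for projective targets. Our targets are
not projective and we rely on the extension in Abe's preprint \cite{Ab},
recalled in Theorem \ref{thmpush}.
We do not compute the terms one at a time.
Instead, we deform all the zero sections to graphs of $1$-forms, using
$n$ general differentials $\omega_1,\ldots,\omega_n$ on $X$.
After the deformation, the terms have no component in common and together
they fill up the Hitchin fiber over the union of the graphs of the
$\omega_i$. The flatness of the Hitchin morphism then shows that their
sum is $[\cN]$ (Proposition \ref{prsum}).

The first part uses the Fourier expansion for $GL_n$. We do not treat
other reductive groups or ramified local systems.

\tableofcontents

\section{Whittaker integrals and Eisenstein series}\label{sEis}

All schemes are assumed separated. We write $\Omega$ for the canonical
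bundle of $X$ and $\Omega^i$ for its tensor powers.
In this section, a field means a finitely generated extension of $k$.

\subsection{Preliminaries on Euler characteristics}\label{ssint}

For a scheme $S$ of finite type over $k$, let $G(S)$ be the Grothendieck
group of constructible $\Ql$-complexes on $S$.

\begin{df}\label{dfcl}
Let $\cY$ be an algebraic stack locally of finite type over $k$.

{\rm 1.} A {\em class} $f$ on $\cY$ is a family of elements
$y^*f\in G(S)$, compatible with pull-back, indexed by the isomorphism
classes of morphisms $y\colon S\to\cY$ from schemes of finite type
over $k$.

{\rm 2.} For two classes $f$ and $f'$ on $\cY$, we write $f\sim f'$ if
$\chi_c(S,y^*f)=\chi_c(S,y^*f')$ for every such $y$.
\end{df}

A constructible complex on $\cY$ defines a class, denoted by the same
letter.
For a field $K$, let $R(K)$ be the Grothendieck ring of continuous
$\Ql$-representations of its absolute Galois group.
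By spreading out, a class $f$ has a value $f(y)\in R(K)$ at each
$y\in\cY(K)$.
A class is determined by its values. This follows by noetherian
induction, because the fundamental group of a connected normal scheme is
a quotient of the Galois group of its function field.

For a scheme $Z$ of finite type over $K$ with a morphism to $\cY$, we
write
$$\int_Zf=[R\Gamma_c(Z_{\bar K},f)]\in R(K).$$
We keep the Galois action because the numerical Euler characteristic does
not satisfy Fubini's theorem in characteristic $p$.
The following rules will be used freely.

(a) The integral is additive for finite partitions of $Z$ into locally
closed subschemes.

(b) Let $\cY'\to\cY$ be representable by schemes and of finite type.
By proper base change, integration along the fibers sends classes on
$\cY'$ to classes on $\cY$. It is transitive, satisfies the projection
formula and preserves $\sim$.
In particular, a morphism $Z'\to Z$ which is bijective on points with
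values in every field does not change the integral.

(c) If $Z$ and the integrand are defined over $k$, the integral is an
integer, since $k$ is algebraically closed.
For example, the integral of $1$ over an affine space is $1$.

By (c) and Macdonald's formula, the integral of $1$ over the symmetric
power $X^{(a)}_K$ is the coefficient $z_a$ of
\begin{equation}
\zeta(u)=\sum_{a\geqq 0}z_au^a=(1-u)^{2g-2}.
\label{eqzeta}
\end{equation}
Since $g\geqq 2$, we have $\zeta(1)=0$.

Let $\Coh_r$ be the stack of coherent sheaves of generic rank $r$ on $X$.
A coherent sheaf $M$ on $X_K$ is isomorphic to $V\oplus T$, where
$T=M_\tor$ is its torsion subsheaf and $V$ is locally free.
We say that $M'\subset M$ has {\em colength} $m$ if $M/M'$ is a torsion
sheaf of degree $m$.
An integral over subsheaves means the integral over the corresponding
Quot scheme.

\begin{lm}\label{lmsplit}
Let $M=V\oplus T$ be as above, let $f$ be a class on $\Coh_{r}$ and let
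$d$ be an integer. Then
$$\int_{M'\subset M}f(M')=
\sum_{d'+d''=d}\ \int_{V'\subset V}\int_{T'\subset T}f(V'\oplus T'),$$
where $M'$ has rank $r$ and degree $d$, $V'$ has rank $r$ and degree
$d'$, and $T'$ has degree $d''$.
The equality remains true if we impose the same constructible condition
on $M'_\tor\subset T$ and on $T'\subset T$.
\end{lm}

\begin{proof}
The triples $(V',T',\gamma)$ with $\gamma\in\Hom(V',T/T')$ form a vector
bundle over the product of the Quot schemes of $V$ and $T$.
Sending such a triple to
$M'=\{(v,t)\in V'\oplus T\mid t\equiv\gamma(v)\bmod T'\}$
defines a morphism to the Quot scheme of $M$, bijective on points with
values in every field, and we have $M'_\tor=T'$.
Over a fiber of the vector bundle, the family $M'$ is an extension of the
constant family $V'$ by the constant family $T'$.
It splits, because $V'$ is locally free and the support of the family
$T'$ is affine.
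Thus $f(M')$ is constant on the fiber, which is an affine space.
\end{proof}

For a class $f$ on $\Coh_r$, we define classes $H_mf$ on $\Coh_r$ and
$P_df$ on $\Coh_{r+1}$ by
$$H_mf(M)=\int_{M'\subset M}f(M'),\qquad
P_df(M)=\int_{M''\subset M}f(M''),$$
where $M'$ has colength $m$, and $M''$ has rank $r$ and degree $d$.
We put $H(u)=\sum_{m\geqq0}u^mH_m$.

\begin{lm}\label{lmHP}
We have $H_mP_d=\sum_{a+b=m}z_a\,P_{d+b}H_b$.
\end{lm}

\begin{proof}
Apply both sides to $f$ and evaluate at $M$. Each term is the integral of
$f(M'')$ over a scheme of chains $M''\subset M'\subset M$ with
$\deg M''=d$. We compare the fibers over a fixed $M''$.
Write $M/M''=L\oplus T$ with $L$ invertible and $T$ torsion.
Let $t_b$ (resp.\ $t'_b$) be the integral of $1$ over the subsheaves of
$T$ of degree $b$ (resp.\ of colength $b$).

For $H_mP_d$, the fiber is the scheme of subsheaves of $L\oplus T$ of
colength $m$. By Lemma \ref{lmsplit}, it contributes
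$\sum_{a+b=m}z_at'_b$.
For $P_{d+b}H_b$, the fiber contributes $t_b$.
The linear dual of $T$ over the base field is isomorphic to $T$, by the
structure theorem for torsion modules over a Dedekind ring.
Taking orthogonal complements, we obtain $t_b=t'_b$.
\end{proof}

\subsection{Eisenstein series}\label{ssEis}

We define classes $\lambda_r$ on $\Coh_0$ by $\lambda_1=1$ and
$\lambda_r=\sum_mH_m\lambda_{r-1}$. Thus $\lambda_r(T)$ is the integral
of $1$ over the scheme of all chains $T_1\subset\cdots\subset T_r=T$.

For $r\geqq1$, let $\Coh'_r$ be the stack of pairs $(M,s)$ of a sheaf $M$
of generic rank $r$ and an injection $s\colon\Omega^{r-1}\to M$.
For such a pair over a field $K$, let $Q(M,s)$ be the scheme of chains
$$0=M_0\subset M_1\subset\cdots\subset M_r\subset M$$
equipped with isomorphisms $\Omega^{r-i}\to M_i/M_{i-1}$, the first of
which is $s$. It is of finite type over $K$ and the sheaf $M/M_r$ is
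torsion.
For $1\leqq i<r$, the class of the extension $M_{i+1}/M_{i-1}$ in
$H^1(X_K,\Omega)=K$ defines a function $\mu_i$ on $Q(M,s)$.
Let $Q^1(M,s)$ be the closed subscheme where all the $\mu_i$ equal $1$.
For a class $f$ on $\Coh_0$, we define the {\em Whittaker integral}
$W_r(f)$, a class on $\Coh'_r$, by
\begin{equation}
W_r(f)(M,s)=\int_{Q^1(M,s)}f(M/M_r).
\label{eqW}
\end{equation}
It vanishes if $\deg M<0$, since $\deg M_r\geqq0$.

\begin{pr}\label{prEis}
There exist classes $\Eis_r$ on $\Coh_r$ for $r\geqq1$, with $\Eis_1=1$,
satisfying the following conditions:

{\rm (1)} Let $r\geqq2$. On every scheme of finite type over $k$ mapping
to $\Coh_r$, the class $P_d\Eis_{r-1}$ vanishes for all but finitely many
$d$, and $\Eis_r=\sum_dP_d\Eis_{r-1}$.

{\rm (2)} We have $\Eis_r(M\otimes L)=\Eis_r(M)$ for every line bundle
$L$ on $X$, and $\Eis_r(V\oplus T)=\Eis_r(V)\lambda_r(T)$ for $V$ locally
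free and $T$ torsion.

{\rm (3)} We have $H(u)\Eis_r(V)=\zeta(u)^r\,\Eis_r(V)$ for $V$ locally
free.

{\rm (4)} For every point $(M,s)$ of $\Coh'_r$, we have
\begin{equation}
\Eis_r(M)=(-1)^{r-1}W_r(\lambda_r)(M,s).
\label{eqEW}
\end{equation}
\end{pr}

\begin{proof}
We use induction on $r$. For $r=1$, the conditions (2) and (4) follow
from $\lambda_1=1$, and (3) is (\ref{eqzeta}).
Let $r\geqq2$ and put $f=\Eis_{r-1}$.
By Lemma \ref{lmsplit} and the conditions (2) and (3) for $r-1$, we have
\begin{equation}
H(u)f(V\oplus T)=\zeta(u)^{r-1}f(V)\cdot H(u)\lambda_{r-1}(T).
\label{eqHf}
\end{equation}
The last factor is a polynomial of degree at most $\deg T$.
The condition (4) for $r-1$ gives
\begin{equation}
f(N')=0\quad
\text{if $\deg N'<0$ and there is an injection $\Omega^{r-2}\to N'$.}
\label{eqvan}
\end{equation}

Let $(M,s)$ be a point of $\Coh'_r$ over a field $K$.
Let $N$ be the cokernel of $s$ and let $\eta\in\Ext^1(N,\Omega^{r-1})$ be
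the class of $M$.
We consider the series
\begin{align*}
P(u)&=\sum_du^{\deg N-d}\,P_df(M),\\
A(u)&=\sum_{m\geqq0}u^m\int_{N'\subset N,\ \eta|N'=0}f(N'),\\
B(u)&=\sum_{m\geqq0}u^m\int_{N'\subset N,\ \eta|N'_\tor=0}f(N')
\end{align*}
in $R(K)((u))$, where $N'$ has colength $m$.
We study $B-A$, $B$ and $P-A$ in turn.

First, we show that $B-A$ is a polynomial of degree at most $\deg N$ and
that
\begin{equation}
(B-A)(1)=(-1)^rW_r(\lambda_r)(M,s).
\label{eqBA}
\end{equation}
By definition, $\lambda_r(M/M_r)$ is the integral of
$\lambda_{r-1}(M'/M_r)$ over the subsheaves $M_r\subset M'\subset M$.
A point of $Q^1(M,s)$ together with such an $M'$ is the same as the
following data: a subsheaf $N'=M'/M_1$ of $N$ of finite colength, an
injection $s'\colon\Omega^{r-2}\to N'$ with $s^{\prime*}\eta=1$ in
$H^1(X_K,\Omega)=K$, and a point of $Q^1(N',s')$.
Hence the condition (4) for $r-1$ gives
$$W_r(\lambda_r)(M,s)=(-1)^r\sum_{m\geqq0}\int_{N'\subset N}c(N')f(N'),$$
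where $c(N')$ is the integral of $1$ over the scheme of injections $s'$
with $s^{\prime*}\eta=1$.

A morphism $\Omega^{r-2}\to N'$ fails to be injective if and only if it
factors through $N'_\tor$.
By Serre duality, the equation $s^{\prime*}\eta=1$ defines a non-empty
affine subspace of $\Hom(\Omega^{r-2},N')$ if and only if
$\eta|N'\neq0$, and similarly for $N'_\tor$.
Thus $c(N')=1$ if $\eta|N'\neq0$ and $\eta|N'_\tor=0$, and $c(N')=0$
otherwise.
The locus where $c(N')=1$ is the domain of integration for $B-A$.
An injection $s'$ exists at each of its points, so the terms with
$m>\deg N$ vanish by (\ref{eqvan}). This proves the assertion.

Second, write $N=V\oplus T$. By Lemma \ref{lmsplit} and the conditions
(2) and (3) for $r-1$, we have
$$B(u)=\zeta(u)^{r-1}f(V)\sum_{m\geqq0}u^m
\int_{T'\subset T,\ \eta|T'=0}\lambda_{r-1}(T'),$$
where $T'$ has colength $m$.
Thus $B$ is a polynomial of degree at most $\deg N_\tor+(r-1)(2g-2)$ and
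$B(1)=0$.

Third, we divide the subsheaves $M''\subset M$ of rank $r-1$ into two
types.
If $M''$ meets the image of $s$ trivially, it maps isomorphically onto a
subsheaf $N'\subset N$.
The subsheaves $M''$ with a given image $N'$ are the splittings of the
extension over $N'$. They form an affine space if $\eta|N'=0$ and do not
exist otherwise.
So the contribution of this type to $P(u)$ is $A(u)$.

For the other type, write $M=V_0\oplus T_0$.
The saturation of $M''$ is $\bar V\oplus T_0$, where $\bar V\subset V_0$
is a subbundle of rank $r-1$ containing the image of
$\Omega^{r-1}\to V_0$.
Conversely, for such a $\bar V$, every subsheaf of $\bar V\oplus T_0$ of
finite colength is of this type. By (\ref{eqHf}), we obtain
$$P(u)-A(u)=\zeta(u)^{r-1}\cdot H(u)\lambda_{r-1}(T_0)\cdot
\sum_e u^{\deg N-\deg T_0-e}\int_{\bar V}f(\bar V),$$
where $\bar V$ runs through these subbundles of degree $e$.
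The degree $e$ is bounded above.
A non-zero differential on $X$ defines an injection
$\Omega^{r-2}\to\Omega^{r-1}\to\bar V$, so the terms with $e<0$ vanish by
(\ref{eqvan}).
Thus $P-A$ is a Laurent polynomial of degree at most
$\deg N+(r-1)(2g-2)$ and $(P-A)(1)=0$.

It follows that $P=(P-A)+B-(B-A)$ is a Laurent polynomial satisfying
\begin{equation}
\begin{aligned}
\deg P&\leqq\max(\deg N,\deg N_\tor)+(r-1)(2g-2),\\
P(1)&=(-1)^{r-1}W_r(\lambda_r)(M,s).
\end{aligned}
\label{eqP}
\end{equation}

We prove (1). Consider a family of sheaves $M$ of generic rank $r$ over a
scheme of finite type.
By (2) for $r-1$, twisting $M$ by a line bundle on $X$ only shifts the
index $d$ of $P_df(M)$.
So we may assume that $M\otimes\Omega^{1-r}$ is generated by global
sections at every point. Then an injection $s$ exists over every residue
field.
The degrees of the subsheaves of the members of the family are bounded
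above. This bounds $\deg N_\tor$ and shows that $P_df$ vanishes on the
family for $d$ large.
By the inequality in (\ref{eqP}), it also vanishes for $-d$ large.
We define $\Eis_r$ by the formula in (1). Then (4) is the equality in
(\ref{eqP}).

The first equality in (2) follows from that for $r-1$.
The second follows from that for $r-1$, Lemma \ref{lmsplit} and the
definition of $\lambda_r$.
Finally, let $V$ be locally free and fix $m$.
Applying (1) to the family of subsheaves of $V$ of colength $m$ and using
Lemma \ref{lmHP}, we obtain
$$H_m\Eis_r(V)=\sum_d\sum_{a+b=m}z_a\,P_{d+b}H_bf(V).$$
Since the subsheaves of $V$ are locally free, the condition (3) for $r-1$
allows us to replace $H_b$ by the coefficient of $u^b$ in
$\zeta(u)^{r-1}$. This proves (3).
\end{proof}

\subsection{Laumon's construction}\label{ssLau}

Let $E$ be a $\Ql$-local system of rank $n$ on $X$.
The stack $\Coh_0^d$ of torsion sheaves of degree $d$ is smooth of
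dimension $0$.
On the dense open substack of sheaves supported at $d$ distinct points
$x_1,\ldots,x_d$, we have the local system with fibers
$\bigotimes_iE_{x_i}$.
Laumon's sheaf $\cL_E$ on $\Coh_0$ is its intermediate extension
\cite[2.1]{FGV}.

We will use the following theorem of Deligne
(\cite[Section 2]{Il}, see also \cite[Proposition 0.2]{SY}).
Let $Z$ be a dense open subscheme of a connected normal proper scheme
$\bar Z$ over $k$ and let $\cF$ and $\cF'$ be lisse sheaves on $Z$.
If they become isomorphic on $Z\times_{\bar Z}S$ for every strict
localization $S$ of $\bar Z$, then $\chi_c(Z,\cF)=\chi_c(Z,\cF')$.
For $\Ql$-coefficients, this follows by reduction modulo $\ell$: the
reductions have the same Brauer characters on the local monodromy groups,
and hence the same wild ramification.

\begin{lm}\label{lmLE}
We have $\cL_E\sim\lambda_n$.
\end{lm}

\begin{proof}
Assume first that $E$ is constant. Then $\bigotimes_iE_{x_i}$ has a basis
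indexed by the maps $\{x_1,\ldots,x_d\}\to\{1,\ldots,n\}$, that is, by
the chains $T_1\subset\cdots\subset T_n=T$.
The stack of all such chains is smooth, and its morphism to $\Coh_0^d$ is
proper and small, as in Springer theory \cite[Section 3]{La1}.
So $\cL_E$ is the direct image of the constant sheaf and its class is
$\lambda_n$.

It remains to show that $\cL_E\sim\cL_{E'}$ for two local systems of the
same rank.
Let $q_1$ and $q_2$ be the projections of $\Coh_0^d\times_{X^{(d)}}X^d$,
and let $IC$ be the intermediate extension of the constant sheaf on the
open substack where the points are distinct.
Since $q_1$ is finite and $E^{\boxtimes d}$ is lisse, we have
\begin{equation}
\cL_E=\bigl(q_{1*}(IC\otimes q_2^*E^{\boxtimes d})\bigr)^{\mathfrak S_d}
\label{eqLE}
\end{equation}
on $\Coh_0^d$.
Let $S$ be a strictly local scheme over $X^{(d)}$.
The corresponding divisor in $X\times S$ is finite over $S$, so $E$ and
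$E'$ become isomorphic on it.
This gives an $\mathfrak S_d$-equivariant isomorphism between
$E^{\boxtimes d}$ and $E^{\prime\boxtimes d}$ on $X^d\times_{X^{(d)}}S$.
By (\ref{eqLE}), the pull-backs of $\cL_E$ and $\cL_{E'}$ to
$\Coh_0^d\times_{X^{(d)}}S$ are isomorphic.

Now let $Z\to\Coh_0^d$ be a morphism from a scheme of finite type.
To compare the Euler characteristics, we may assume that $Z$ is connected
and normal and that the cohomology sheaves of the two pull-backs are
lisse.
Take a normal compactification $\bar Z$ to which $Z\to X^{(d)}$ extends.
By the previous paragraph, Deligne's theorem applies to the cohomology
sheaves in each degree.
\end{proof}

Let $\Bun'_n\subset\Coh'_n$ be the open substack where $M$ is locally
free and let $\rho\colon\Bun'_n\to\Bun_n$ be the morphism forgetting $s$.
Let $\cL_\psi$ be a non-trivial Artin--Schreier sheaf on $\mathbf A^1$.
Laumon's complex $\Aut'_E$ on $\Bun'_n$ is defined in \cite[3.1]{FGV} as
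a direct image with compact support. Up to a shift depending only on
$\deg M$, its stalk at $(M,s)$ is the compactly supported cohomology of
$Q(M,s)$ with coefficients in
$$\cL_E(M/M_n)\otimes\cL_\psi(\mu_1+\cdots+\mu_{n-1}).$$

\begin{pr}\label{prAut}
For every local system $E$ of rank $n$, we have
$\Aut'_E\sim\pm\rho^*\Eis_n$, where the sign depends only on $\deg M$.
\end{pr}

\begin{proof}
Consider the morphism from $Q(M,s)$ to the scheme of chains of subsheaves
of $M$ that forgets the isomorphisms.
A non-empty fiber is isomorphic to $\mathbf G_m^{n-1}$. In suitable
coordinates $t_i$, we have $\mu_i=c_it_i$ on it, with constants $c_i$.
The integral of $\cL_\psi(ct)$ over $\mathbf G_m$ is $-1$ if $c\neq0$ and
is $0$ if $c=0$.
On the other hand, the fiber meets $Q^1(M,s)$ in one rational point if no
$c_i$ vanishes, and does not meet it otherwise.
Thus the class of $\Aut'_E$ is $\pm W_n(\cL_E)$.
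By Lemma \ref{lmLE}, we have $W_n(\cL_E)\sim W_n(\lambda_n)$, and we
conclude by (\ref{eqEW}).
\end{proof}

We recall the properties of the automorphic sheaf that we need.
They are proved in \cite{FGV} assuming a vanishing conjecture, which is
proved in \cite{Ga2}.

\begin{thm}[\cite{FGV}, \cite{Ga2}]\label{thmFGV}
Assume that $E$ is irreducible. Then there is a Hecke eigensheaf $\Aut_E$
for $E$, perverse and irreducible on each connected component $\Bun_n^d$,
satisfying the following conditions:

{\rm (1)} For $x\in X(k)$, the pull-back of $\Aut_E$ by $M\mapsto M(x)$
is isomorphic to $\Aut_E$.

{\rm (2)} There is a line bundle $L$ on $X$ such that, for $d$ large,
$\rho^*\Aut_E$ is isomorphic to a shift of $\Aut'_E$ over the open
substack of $\Bun^d_n$ where $\Hom(M,L)=0$.
\end{thm}

\begin{cor}\label{corAE}
Assume that $E$ is irreducible and let $y\colon S\to\Bun_n^d$ be a
morphism from a scheme of finite type over $k$.
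Then $y^*\Aut_E\sim\pm y^*\Eis_n$.
\end{cor}

\begin{proof}
Both classes are invariant under $M\mapsto M(x)$, by Theorem
\ref{thmFGV} (1) and Proposition \ref{prEis} (2).
After twisting sufficiently many times, we may assume that $y$ factors
through the open substack in Theorem \ref{thmFGV} (2), and that
$S\times_{\Bun_n}\Bun'_n$ is the complement of the zero section in a
vector bundle of positive rank on $S$.
Then $y$ lifts to $\Bun'_n$ on each member of a finite partition of $S$,
and we apply Proposition \ref{prAut}.
\end{proof}

\section{Characteristic cycles and the nilpotent cone}\label{sCC}

\subsection{The Hitchin morphism}\label{ssHit}

Put $D=n^2(g-1)=\dim\Bun_n$.
By a {\em chart}, we mean a smooth morphism $U\to\Bun_n$ from a connected
scheme of finite type over $k$. If $c$ is its relative dimension, then
$\dim U=D+c$.

The cotangent complex of $\Bun_n$ at $M$ is
$R\Gamma(X,\cEnd M\otimes\Omega)$.
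On a chart, it is represented by the complex
$[\Omega^1_U\to\Omega^1_{U/\Bun_n}]$ in degrees $0$ and $1$.
Thus the scheme $T_U$ of points of $U$ equipped with a Higgs field
$\varphi\colon M\to M\otimes\Omega$ is the closed subscheme of $T^*U$
defined as the kernel of $T^*U\to T^*(U/\Bun_n)$.
The characteristic polynomial of $\varphi$ defines the Hitchin morphism
$$h\colon T_U\to\mathcal A=\bigoplus_{i=1}^nH^0(X,\Omega^i).$$
The affine space $\mathcal A$ has dimension $D+1$.
We put $\cN_U=h^{-1}(0)$, as a scheme.

The next lemma is well known in characteristic $0$ \cite{La2},
\cite{BD}, \cite{Gi}. We give a proof valid for every $p$.

\begin{lm}\label{lmflat}
The morphism $h\colon T_U\to\mathcal A$ is flat and every irreducible
component of its fibers has dimension $\dim U$.
\end{lm}

\begin{proof}
We first show that $\dim\cN_U\leqq\dim U$.
Consider the stack of triples $(M,K_\bullet,\varphi)$, where $K_\bullet$
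is a finite increasing filtration of $M$ by subbundles and
$\varphi K_i\subset K_{i-1}\otimes\Omega$.
Let $\mathfrak n\subset\mathfrak p\subset\cEnd M$ be the subbundles of
endomorphisms sending each $K_i$ to $K_{i-1}$ and to $K_i$ respectively.
The deformations of the triple are governed by the complex
$[\mathrm{ad}\,\varphi\colon\mathfrak p\to\mathfrak n\otimes\Omega]$.
On the open substack where $\mathrm{ad}\,\varphi$ is generically
surjective, the second hypercohomology vanishes.
Since $\mathfrak n$ is dual to $\cEnd M/\mathfrak p$ by the trace
pairing, this open substack is smooth of dimension
$$-\chi(\mathfrak p)+\chi(\mathfrak n\otimes\Omega)
=-\chi(\mathfrak p)-\chi(\cEnd M/\mathfrak p)=D.$$

For a nilpotent Higgs field over any field, put
$K_i=\mathrm{Ker}\,\varphi^i$.
At the generic point of the curve, the centralizer of $\varphi$ lies in
$\mathfrak p$. By the Jordan normal form, its dimension is
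$\sum_i(\mathrm{rank}\,K_i/K_{i-1})^2
=\mathrm{rank}\,\mathfrak p/\mathfrak n$.
So $\mathrm{ad}\,\varphi$ is generically surjective.
Hence every point of $\cN_U$ lies in the image of a smooth scheme of
dimension $D+c$, and $\dim\cN_U\leqq\dim U$.

The locus in $T_U$ where the fiber of $h$ has dimension greater than
$\dim U$ is closed and stable under scaling of $\varphi$.
If it were non-empty, it would meet $\cN_U$. So it is empty and
$\dim T_U\leqq\dim U+\dim\mathcal A$.

The cokernel of $\Omega^1_U\to\Omega^1_{U/\Bun_n}$ surjects onto $\cO_U$,
by the morphism dual to the inclusion of the scalars in $\mathrm{End}\,M$.
Thus $T_U$ is locally defined in $T^*U$ by $c-1$ equations.
Since $2\dim U-(c-1)=\dim U+\dim\mathcal A$, it is a local complete
intersection of this dimension, and in particular Cohen--Macaulay.
As $\mathcal A$ is regular, the assertion follows from the bound on the
dimension of the fibers.
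\end{proof}

We fix $\omega_1,\ldots,\omega_n\in H^0(X,\Omega)$ satisfying the
following conditions: for $i\neq j$, the differential $\omega_i-\omega_j$
has only simple zeros, and for distinct $i,j,l$, the differentials
$\omega_i-\omega_j$ and $\omega_i-\omega_l$ have no common zero.
A general choice satisfies them. Indeed, the canonical linear system has
no base point and defines either a closed immersion or a separable double
covering of a rational normal curve, so its general member is reduced.
The union $\Sigma\subset T^*X$ of the graphs of the $\omega_i$ is then a
reduced curve with only nodes as singularities.
Let
$$b\colon\mathbf A^1\to\mathcal A$$
send $t$ to the coefficients of the polynomial $\prod_i(y-t\omega_i)$.

We say that a Higgs bundle $(M,\varphi)$ is {\em regular} if $M$ is
everywhere locally generated by one section as a module over the algebra
generated by $\cO_X$ and $\varphi$. This is an open condition on $T_U$.

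\begin{lm}\label{lmreg}
The regular Higgs bundles are dense in $h^{-1}(b(1))$.
\end{lm}

\begin{proof}
By the Cayley--Hamilton theorem, a geometric point of the fiber defines a
torsion free $\cO_\Sigma$-module of rank $1$ on each component.
At a node, such a module is either free or isomorphic to the
normalization of $\cO_\Sigma$.
So, if it is not regular, it is the direct image of a line bundle on the
normalization $\Sigma'$ of $\Sigma$ at some set of $\delta>0$ nodes.
We have $\chi(\cO_\Sigma)=\sum_{i=0}^{n-1}\chi(\Omega^{-i})=-D$.
Hence the Picard stack of $\Sigma'$ has dimension
$-\chi(\cO_{\Sigma'})=D-\delta$, and its fiber product with $U$ over
$\Bun_n$ has dimension less than $\dim U$.
We conclude by Lemma \ref{lmflat}.
\end{proof}

\subsection{Direct image of the zero section}\label{ssFl}

We recall some notation from \cite[2.1]{Sa}.
Let $\pi\colon Y\to U$ be a proper morphism of equidimensional smooth
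schemes and consider
$$T^*Y\xleftarrow{\ d\pi\ }Y\times_UT^*U\longrightarrow T^*U.$$
For a closed conical subset $C\subset T^*Y$, let $\pi_\circ C\subset T^*U$
be the image of $d\pi^{-1}(C)$.
The refined Gysin map for the first arrow followed by push-forward for
the second defines
$\pi_!\colon\mathrm{CH}_{\dim Y}(C)\to\mathrm{CH}_{\dim U}(\pi_\circ C)$.

We fix a chart $U\to\Bun_n^{d_n}$.
For $\bd=(d_1,\ldots,d_{n-1})\in\mathbf Z^{n-1}$, let $\Fl_\bd$ be the
stack of chains
$$M_1\xrightarrow{\ \iota_1\ }M_2\longrightarrow\cdots
\xrightarrow{\ \iota_{n-1}\ }M_n=M,$$
where $M_i$ is a vector bundle of rank $i$ and degree $d_i$ on $X$ and
each $\iota_i$ is an injection of sheaves over every point of the base.
We put $M_0=0$. The quotients $M_i/M_{i-1}$ are flat over the base, but
they may have torsion.
Let
$$\pi_\bd\colon Y_\bd=\Fl_\bd\times_{\Bun_n}U\to U$$
be the projection. It is an iterated Quot scheme, and so it is
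projective.

The deformations of a chain are governed by the complex
\begin{equation}
\bigoplus_{i=1}^n\cEnd M_i\to\bigoplus_{i=1}^{n-1}\cHom(M_i,M_{i+1}),
\qquad(a_i)\mapsto(a_{i+1}\iota_i-\iota_ia_i).
\label{eqdef}
\end{equation}

\begin{lm}[{cf.\ \cite{La3}}]\label{lmFl}
The scheme $Y_\bd$ is smooth and equidimensional. Among the $\bd$ for
which it is non-empty, the parity of its dimension is constant.
\end{lm}

\begin{proof}
Since the $\iota_i$ are injective, (\ref{eqdef}) is generically
surjective and its second hypercohomology vanishes.
So $\Fl_\bd$ is smooth of dimension
$$\sum_{i=1}^ni^2(g-1)+
\sum_{i=1}^{n-1}\bigl(i\,d_{i+1}-(i+1)d_i-i(i+1)(g-1)\bigr).$$
For $i<n$, the coefficient of $d_i$ in this expression is $-2$.
\end{proof}

By Serre duality, the cotangent complex of $\Fl_\bd$ is the
hypercohomology of the complex
\begin{equation}
\bigoplus_{i=1}^{n-1}\cHom(M_{i+1},M_i)\otimes\Omega\to
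\bigoplus_{i=1}^n\cEnd M_i\otimes\Omega
\label{eqcot}
\end{equation}
placed in degrees $-1$ and $0$. Its differential sends $(\theta_i)$ to
$(\iota_{i-1}\theta_{i-1}-\theta_i\iota_i)$, with $\theta_0=\theta_n=0$.
The pull-back to $\Fl_\bd$ of a Higgs field $\varphi$ on $M$ is the
covector defined by $(0,\ldots,0,\varphi)$.
Put $\omega_{n+1}=0$. The scalars $(\omega_i-\omega_{i+1})_{1\leqq i\leqq n}$
form a section of the last term of (\ref{eqcot}), functorial in the
chain. They define a $1$-form on $\Fl_\bd$, and we write $\alpha$ for it
and for its pull-back to $Y_\bd$. Let
$$Z_\bd\subset(Y_\bd\times_UT^*U)\times\mathbf A^1$$
be the closed subscheme of points $(y,\xi,t)$ defined by the equation
$d\pi_\bd(\xi)=t\alpha$.

\begin{lm}\label{lmZ}
The scheme $Z_\bd$ represents the triples consisting of a point of
$Y_\bd$, a scalar $t$ and a Higgs field $\varphi$ on $M$ such that
\begin{equation}
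(\varphi-t\omega_i)M_i\subset M_{i-1}\otimes\Omega
\qquad(1\leqq i\leqq n).
\label{eqZ}
\end{equation}
For such a triple, we have $h(\varphi)=b(t)$.
\end{lm}

\begin{proof}
Let $S$ be an affine scheme over $Y_\bd\times\mathbf A^1$.
Since $U\to\Bun_n$ is smooth, we have a distinguished triangle
$L_{\Bun_n}\to L_U\oplus L_{\Fl_\bd}\to L_{Y_\bd}\to$
of the cotangent complexes pulled back to $S$.
As $L_{Y_\bd}$ is a vector bundle in degree $0$, the sequence
$$0\to H^0(L_{\Bun_n})\to H^0(L_U)\oplus H^0(L_{\Fl_\bd})
\to H^0(L_{Y_\bd})$$
is exact.
So the solutions $\xi$ of $d\pi_\bd(\xi)=t\alpha$ are the Higgs fields
$\varphi$ whose pull-back to $\Fl_\bd$ equals $t\alpha$.

The open subset of $X\times S$ where the $M_i$ are subbundles of $M$ is
dense in every fiber over $S$, and hence schematically dense.
The morphism (\ref{eqcot}) is injective there, and therefore everywhere.
Thus a global section of its target defines the zero covector if and only
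if it is the image of a global section $(\theta_i)$.
The condition on $\varphi$ therefore means that there exist $\theta_i$
such that
$$\varphi-t\omega_n=\iota_{n-1}\theta_{n-1},\qquad
\theta_i\iota_i-t(\omega_i-\omega_{i+1})=\iota_{i-1}\theta_{i-1}
\quad(1\leqq i<n).$$
By descending induction, these equations say that $\theta_{i-1}$ is the
restriction of $\varphi-t\omega_i$ to $M_i$.
So they can be solved if and only if (\ref{eqZ}) holds.
The equality $h(\varphi)=b(t)$ can be checked on the same open subset,
where $\varphi$ is triangular.
\end{proof}

Taking $t=0$, we obtain
\begin{equation}
\pi_{\bd\circ}(T^*_{Y_\bd}Y_\bd)\subset\cN_U
\label{eqinc}
\end{equation}
for the zero section $T^*_{Y_\bd}Y_\bd$.
By Lemma \ref{lmflat}, the class $\pi_{\bd!}[T^*_{Y_\bd}Y_\bd]$ is
therefore a well-defined cycle, a linear combination of irreducible
components of $\cN_U$.

\begin{pr}\label{prsum}
The cycle $\pi_{\bd!}[T^*_{Y_\bd}Y_\bd]$ is $0$ for all but finitely many
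$\bd$, and we have
\begin{equation}
\sum_\bd\pi_{\bd!}[T^*_{Y_\bd}Y_\bd]=[\cN_U].
\label{eqsum}
\end{equation}
\end{pr}

\begin{proof}
Let $Z=T_U\times_{\mathcal A}\mathbf A^1$ be the base change of $h$ by
$b$.
By Lemma \ref{lmflat}, it is flat over $\mathbf A^1$ and equidimensional
of dimension $\dim U+1$. Its fiber at $t=0$ is $\cN_U$.
Let $Z^\circ\subset Z$ be the open subscheme where $t\neq0$ and $\varphi$
is regular.
Scaling identifies the part $t\neq0$ of $Z$ with
$h^{-1}(b(1))\times\mathbf G_m$.
So $Z^\circ$ is dense, by flatness and Lemma \ref{lmreg}.

By Lemma \ref{lmZ}, forgetting the chain defines proper morphisms
$q_\bd\colon Z_\bd\to Z$.
We show that their disjoint union is an isomorphism over $Z^\circ$.
Consider a point $(M,\varphi,t)$ of $Z^\circ$ with values in a scheme $S$
of finite type.
Locally on $X\times S$, after trivializing $\Omega$, we have
$M\cong\cO[y]/\prod_j(y-t\omega_j)$, with $\varphi$ acting as $y$.
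Let $M_i\subset M$ be the image of $\prod_{j>i}(\varphi-t\omega_j)$.
The local description shows that the $M_i/M_{i-1}$ are line bundles and
that
\begin{equation}
(\varphi-t\omega_i)M_i=M_{i-1}\otimes\Omega.
\label{eqcan}
\end{equation}
The degrees of the $M_i$ are locally constant on $S$, so we obtain a
point of $\coprod_\bd Z_\bd$.
Let $M'_\bullet$ be another chain satisfying (\ref{eqZ}) and assume that
$M'_i=M_i$.
Then $M'_{i-1}\supset M_{i-1}$ by (\ref{eqcan}).
The surjection $M_i/M_{i-1}\to M_i/M'_{i-1}$ is an isomorphism on each
fiber over $S$, since its source is a line bundle and its target has
generic rank $1$.
As the target is flat over $S$, it is an isomorphism.
Thus $M'_\bullet=M_\bullet$ by descending induction, which proves the
assertion.
Consequently, $Z^\circ$ is the disjoint union of open subschemes
$Z_\bd^\circ\cong q_\bd^{-1}(Z^\circ)$. Only finitely many of them are
non-empty, because $Z$ is of finite type.

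The scheme $Z_\bd$ is the zero scheme of the section $d\pi_\bd-t\alpha$
of a vector bundle of rank $\dim Y_\bd$ on a smooth scheme of dimension
$\dim Y_\bd+\dim U+1$. Let
$$\gamma_\bd\in\mathrm{CH}_{\dim U+1}(Z_\bd)$$
be its localized top Chern class \cite[14.1]{Fu}.
The push-forward $q_{\bd*}\gamma_\bd$ is a cycle of top dimension on $Z$,
so it is determined by its restriction to $Z^\circ$.
The open subscheme $q_\bd^{-1}(Z^\circ)$ has the expected dimension.
Hence the restriction of $\gamma_\bd$ to it is its fundamental cycle
\cite[Proposition 14.1]{Fu}, and the restriction of $q_{\bd*}\gamma_\bd$
to $Z^\circ$ is $[Z_\bd^\circ]$. We obtain
\begin{equation}
\sum_\bd q_{\bd*}\gamma_\bd=[Z],
\label{eqfam}
\end{equation}
with only finitely many non-zero terms.

We apply to (\ref{eqfam}) the Gysin map for $\{0\}\to\mathbf A^1$.
By flatness, the right hand side gives $[\cN_U]$.
The Gysin map commutes with proper push-forward and with the formation of
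localized top Chern classes \cite[Theorems 6.2 and 6.4]{Fu}.
At $t=0$, the localized top Chern class of the section $d\pi_\bd$ is the
refined pull-back of $[T^*_{Y_\bd}Y_\bd]$ to $Y_\bd\times_UT^*U$.
Thus the term $q_{\bd*}\gamma_\bd$ gives
$\pi_{\bd!}[T^*_{Y_\bd}Y_\bd]$.
\end{proof}

\subsection{Characteristic cycle of the automorphic sheaf}\label{ssmain}

Let $U$ be an equidimensional smooth scheme of finite type over $k$.
For a constructible complex $\cF$ on $U$ with coefficients in a finite
field of characteristic $\ell$, we have the singular support $SS\cF$
\cite{Be} and the characteristic cycle $CC\cF$
\cite[Definition 5.10]{CC}. The latter is additive in $\cF$.
By \cite[Proposition 3.4]{SY}, two such complexes have the same
characteristic cycle if their pull-backs to every scheme of finite type
over $U$ have the same Euler characteristic with compact support.

For a $\Ql$-complex $\cF$, one defines $CC\cF$ as the characteristic
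cycle of the reduction of an integral model.
Reduction preserves Euler characteristics. So this is independent of the
model and defines an additive function on $G(U)$ such that
\begin{equation}
f\sim f'\quad\text{implies}\quad CCf=CCf'.
\label{eqSY}
\end{equation}
If $\cF$ is a lisse sheaf, then
$CC\cF=(-1)^{\dim U}\,\mathrm{rank}\,\cF\cdot[T^*_UU]$ by
\cite[Lemma 5.11]{CC}.
If $\cF$ is perverse, it has a torsion free perverse model, whose
reduction is perverse.
By \cite[Proposition 5.14]{CC}, the cycle $CC\cF$ is then effective and
its support, denoted by $SS\cF$, is the singular support of this
reduction.
In particular, by \cite[Lemma 2.1]{Be}, a perverse sheaf $\cF$ is a shift
of a lisse sheaf if and only if $SS\cF$ lies in the zero section.

\begin{thm}[Saito, Abe]\label{thmpush}
Let $\pi\colon Y\to U$ be a projective morphism of equidimensional smooth
schemes of finite type over $k$ and let $\cF$ be a constructible complex
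on $Y$ with coefficients in a finite field of characteristic $\ell$.
If $\dim\pi_\circ SS\cF\leqq\dim U$, then we have an equality of cycles
$$CC\,R\pi_*\cF=\pi_!CC\cF.$$
\end{thm}

For $U$ projective, this is \cite[Theorem 2.2.5]{Sa}.
For general $U$, the first theorem in the introduction of \cite{Ab} gives
the equality in $\mathrm{CH}_{\dim U}(\pi_\circ SS\cF)[1/p]$, without the
assumption on the dimension.
Under that assumption, the Chow group is the free abelian group on the
irreducible components of dimension $\dim U$, so it is unnecessary to
invert $p$.

\begin{thm}\label{thmCC}
Let $X$ be a connected projective smooth curve of genus $g\geqq2$ over an
algebraically closed field of characteristic $p>0$ and let $E$ be an
irreducible $\Ql$-local system of rank $n$ on $X$. Then
\begin{equation}
CC\,\Aut_E=[\cN].
\label{eqmain}
\end{equation}
Namely, for every chart $y\colon U\to\Bun_n$ of relative dimension $c$,
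the characteristic cycle of the perverse sheaf $y^*\Aut_E[c]$ is the
cycle $[\cN_U]$ of the closed subscheme $\cN_U\subset T^*U$.
\end{thm}

\begin{proof}
We first show that every finite subset of $\mathbf Z^{n-1}$ is contained
in a finite subset $\Delta$ such that
\begin{equation}
y^*\Eis_n=\sum_{\bd\in\Delta}[R\pi_{\bd*}\Ql]
\label{eqfin}
\end{equation}
in $G(U)$.
This statement makes sense for any family of vector bundles of constant
degree over a scheme of finite type, and we prove it in that generality
by induction on $n$. It is clear for $n=1$.
By Proposition \ref{prEis} (1), the class $y^*\Eis_n$ is the sum of the
$y^*P_d\Eis_{n-1}$ over any sufficiently large finite set of integers
$d=d_{n-1}$.
For each of them, we apply the induction hypothesis to the universal
subsheaf of rank $n-1$ on the Quot scheme, which is a family of vector
bundles, and take the direct image. This gives (\ref{eqfin}).

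Choose $\Delta$ containing the indices of all the non-zero terms in
(\ref{eqsum}).
The characteristic cycle of the constant sheaf on $Y_\bd$ is
$\varepsilon[T^*_{Y_\bd}Y_\bd]$, where the sign
$\varepsilon=(-1)^{\dim Y_\bd}$ is independent of $\bd$ by Lemma
\ref{lmFl}.
By (\ref{eqinc}) and Lemma \ref{lmflat}, Theorem \ref{thmpush} applies to
$\pi_\bd$ and the constant sheaf $\mathbf F_\ell$.
Together with (\ref{eqfin}) and Proposition \ref{prsum}, it gives
$$CC\,y^*\Eis_n
=\varepsilon\sum_{\bd\in\Delta}\pi_{\bd!}[T^*_{Y_\bd}Y_\bd]
=\varepsilon[\cN_U].$$
By Corollary \ref{corAE} and (\ref{eqSY}), we obtain
$CC(y^*\Aut_E[c])=\pm[\cN_U]$.
The cycle $[\cN_U]$ is non-zero, as $\cN_U$ contains the zero section.
The left hand side is effective, as $y^*\Aut_E[c]$ is perverse.
Hence the sign is $+$.
\end{proof}

Following \cite{La2}, a vector bundle is called {\em very stable} if it
has no non-zero nilpotent Higgs field.

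\begin{cor}\label{corrk}
Let $X$ and $E$ be as in Theorem {\rm\ref{thmCC}}.

{\rm 1.} The singular support of $\Aut_E$ is the whole global nilpotent
cone.

{\rm 2.} The largest open substack of $\Bun_n$ on which $\Aut_E$ is a
shift of a lisse sheaf is that of the very stable bundles. The rank of
this lisse sheaf is
\begin{equation}
\prod_{i=1}^ni^{(2i-1)(g-1)}.
\label{eqrk}
\end{equation}
\end{cor}

\begin{proof}
1. Every irreducible component of $\cN_U$ has a positive coefficient in
$[\cN_U]$.

2. The first assertion follows from 1.
By Theorem \ref{thmCC}, the rank is the coefficient of the zero section
in $[\cN_U]$.
Let $M$ be the vector bundle at the generic point of $U$, defined over
the function field $K$.
Since $\cN_U$ is conical of dimension $\dim U$, its fiber over this point
is supported at $0$, and the coefficient is the length of this fiber.
The fiber is defined in the vector space $H^0(X_K,\cEnd M\otimes\Omega)$
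by the $D+1$ coordinates of $h$.
This space has dimension $D+\dim\mathrm{End}\,M\geqq D+1$.
So its dimension is $D+1$ and the coordinates of $h$ form a regular
sequence of homogeneous polynomials.
The length is the product of their degrees.
For $i\geqq2$, the number of those of degree $i$ is
$\dim H^0(X,\Omega^i)=(2i-1)(g-1)$.
\end{proof}

The following example checks Corollaries \ref{corAE} and \ref{corrk}
against a classical count.

\begin{ex}
{\rm
Let $n=g=2$ and let $M$ be a very stable bundle of degree $1$.
By (\ref{eqinc}), the morphisms $\pi_\bd$ are smooth over $M$.
So the scheme $Y_d(M)$ of line subsheaves of degree $d$ is smooth of
dimension $-2d$, and it is empty for $d>0$.
Let $\nu$ be the number of points of $Y_0(M)$.
For a line bundle $L$ of degree $d$, the space $H^1(X,M\otimes L^{-1})$
is dual to $\Hom(L',M)$, where
$L'=\det M\otimes L^{-1}\otimes\Omega^{-1}$ has degree $-1-d$.
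Hence the fibers of $Y_{-1}(M)\to\mathrm{Pic}^{-1}X$ are points, except
for $\nu$ projective lines, and $Y_d(M)$ is a projective space bundle
over $\mathrm{Pic}^dX$ for $d\leqq-2$.
Since $\chi(\mathrm{Pic}^dX)=0$, we obtain
$\Eis_2(M)=\sum_d\chi(Y_d(M))=2\nu$.
The rank (\ref{eqrk}) is $8$, so $\nu=4$.
This is the classical number $2^g$ of maximal line subbundles.
}
\end{ex}

\begin{thebibliography}{99}

\bibitem{Ab}
T.~Abe, {\em Ramification theory from homotopical point of view, I},
arXiv:2206.02401.

\bibitem{AGKRRV}
D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and
Y.~Varshavsky, {\em The stack of local systems with restricted variation
and geometric Langlands theory with nilpotent singular support},
arXiv:2010.01906.

\bibitem{Be}
A.~Beilinson, {\em Constructible sheaves are holonomic},
Selecta Math. 22 (2016), 1797--1819.

\bibitem{BD}
A.~Beilinson and V.~Drinfeld, {\em Quantization of Hitchin's integrable
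system and Hecke eigensheaves}, preprint.

\bibitem{Dr}
V.~Drinfeld, {\em Two-dimensional $\ell$-adic representations of the
fundamental group of a curve over a finite field and automorphic forms on
$GL(2)$}, Amer. J. Math. 105 (1983), 85--114.

\bibitem{FGV}
E.~Frenkel, D.~Gaitsgory and K.~Vilonen, {\em On the geometric Langlands
conjecture}, J. Amer. Math. Soc. 15 (2002), 367--417.

\bibitem{Fu}
W.~Fulton, {\em Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Ga1}
D.~Gaitsgory, {\em Automorphic sheaves and Eisenstein series},
thesis, Tel Aviv University, 1997.

\bibitem{Ga2}
D.~Gaitsgory, {\em On a vanishing conjecture appearing in the geometric
Langlands correspondence}, Ann. of Math. 160 (2004), 617--682.

\bibitem{GR1}
D.~Gaitsgory and S.~Raskin, {\em Proof of the geometric Langlands
conjecture I: construction of the functor}, arXiv:2405.03599.

\bibitem{GR2}
D.~Gaitsgory and S.~Raskin, {\em Geometric Langlands in positive
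characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem{Gi}
V.~Ginzburg, {\em The global nilpotent variety is Lagrangian},
Duke Math. J. 109 (2001), 511--519.

\bibitem{Il}
L.~Illusie, {\em Th\'eorie de Brauer et caract\'eristique
d'Euler--Poincar\'e (d'apr\`es P.~Deligne)},
Ast\'erisque 82--83 (1981), 161--172.

\bibitem{La1}
G.~Laumon, {\em Correspondance de Langlands g\'eom\'etrique pour les
corps de fonctions}, Duke Math. J. 54 (1987), 309--359.

\bibitem{La2}
G.~Laumon, {\em Un analogue global du c\^one nilpotent},
Duke Math. J. 57 (1988), 647--671.

\bibitem{La3}
G.~Laumon, {\em Faisceaux automorphes li\'es aux s\'eries d'Eisenstein},
in Automorphic forms, Shimura varieties, and $L$-functions, Vol.~I,
Academic Press, 1990, 227--281.

\bibitem{CC}
T.~Saito, {\em The characteristic cycle and the singular support of a
constructible sheaf}, Invent. Math. 207 (2017), 597--695.

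\bibitem{Sa}
T.~Saito, {\em Characteristic cycles and the conductor of direct image},
J. Amer. Math. Soc. 34 (2021), 369--410.

\bibitem{SY}
T.~Saito and Y.~Yatagawa, {\em Wild ramification determines the
characteristic cycle}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017),
1065--1079.

\bibitem{SL}
{\em A proof of the Gaitsgory--Raskin characteristic cycle identity in
geometric Langlands for central quotients of $\mathrm{SL}_n$},
arXiv:2612.51055.

\end{thebibliography}

\end{document}
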